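# The Complexity of Random-Facet Strategy Improvement

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random-Facet is the randomized pivot rule behind the subexponential bounds for the simplex method and for strategy improvement. Its analysis has been known since 1994 to be essentially tight for abstract problems. For actual games and linear programs of size $m$, the upper bound is $2^{\tilde O(\sqrt m)}$, while the best lower bound has been $2^{\tilde\Omega(m^{1/3})}$. We close this gap. If the improving player has $n$ vertices and $m$ edges, with $2n\le m\le 2^n$, then the worst-case expected number of switches is $2^{\Theta(\sqrt{n\log(m/n)})}$ for parity games, discounted games and simple stochastic games. The lower bound already holds for shortest paths in acyclic graphs. It follows that the bound of Matoušek, Sharir and Welzl is tight, up to the constant in the exponent, for linear programs with $d$ variables and between $d^{1+\varepsilon}$ and $2^d$ constraints. The same construction shows that the variant of Random-Facet that uses a single random permutation can need $2^{\Omega(n)}$ expected switches.

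## 1. Introduction

Strategy improvement solves a game on a graph by local search. One player, the improver, holds a positional strategy and repeatedly switches to edges that improve it, until no such edge remains. On one-player games, switching one edge at a time is the simplex method. The number of iterations depends on the rule that selects the edges.

The natural deterministic choice behaves badly. Friedmann [Fri11] showed that the all-switches rule takes exponential time on parity games. Fearnley and Savani [FS18] showed that predicting its run is PSPACE-complete, as part of a programme to understand the limits of the existing rules. Zhong and Ye [ZY26] recently showed that it is exponential even on deterministic one-player games.

**The power of randomized pivoting.** Randomization gives much better guarantees. The Random-Facet rule of Kalai [Kal92] and of Matoušek, Sharir and Welzl [MSW96] sets a random edge aside, solves the rest of the problem recursively, and then puts the edge back. It makes $2^{\tilde O(\sqrt m)}$ expected switches on instances with $m$ edges. Ludwig [Lud95] brought it to games.

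The analysis uses very little about the instance, so one could hope that the rule is much faster on real games and linear programs. Matoušek [Mat94] showed that the analysis is essentially tight on abstract problems. However, Gärtner [Gär02] showed that the rule takes quadratic time on those of Matoušek's cubes that come from linear programs.

Friedmann, Hansen and Zwick [FHZ11a, FHZ11b] gave the first superpolynomial lower bounds on real instances. Their original claim of $2^{\tilde\Omega(\sqrt m)}$ relied on an equivalence between Random-Facet and a variant that uses one random permutation. They later found this equivalence to be false [FHZ14a]. The bound that stands for Random-Facet is $2^{\tilde\Omega(m^{1/3})}$ [FHZ14b], and we know of no later improvement.

**Our contribution.** We determine the worst-case behaviour of Random-Facet on games, up to the constant in the exponent. Graphs may have parallel edges, and $\log$ denotes the binary logarithm.

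**Theorem 1.1.** *There is a constant $c>0$ with the following property. For all sufficiently large $n$ and all $m$ with $2n\le m\le 2^n$, there is an acyclic shortest-path instance with at most $n$ non-sink vertices, each of outdegree at most $m/n$, and a starting strategy, from which Random-Facet makes at least*
$$2^{c\sqrt{n\log(m/n)}}$$
*switches in expectation.*

For outdegree two this is $2^{\Omega(\sqrt n)}$, against Gärtner's upper bound of $e^{2\sqrt n}$ [Gär02]. For larger outdegrees it matches the order of the exponent in Zwick's recent upper bound for non-binary games [Zwi26].

**Corollary 1.2.** *Let $2n\le m\le 2^n$, and consider games in which the improver has at most $n$ vertices and at most $m$ edges. The worst-case expected number of switches of Random-Facet is $2^{\Theta(\sqrt{n\log(m/n)})}$ for parity games with the valuation of Vöge and Jurdziński, for discounted games, and for stopping simple stochastic games. The lower bound also holds for mean-payoff games with the gain-bias valuation.*

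Shortest-path problems are linear programs, so we also obtain a result for the simplex method.

**Corollary 1.3.** *Fix $\varepsilon>0$ and let $d^{1+\varepsilon}\le m\le 2^d$. On nondegenerate linear programs with at most $d$ equations and at most $m$ nonnegative variables, the worst-case expected number of pivots of Random-Facet is $2^{\Theta(\sqrt{d\log m})}$.*

By duality, this is also the worst case of the algorithm of [MSW96] on $d$ variables and $m$ inequalities. The range includes $m=\Theta(d^2)$, which is the size of the subproblems left by Clarkson's sampling reduction [Cla95].

Finally, we consider the one-permutation variant, for which the known lower bound is $2^{\tilde\Omega(\sqrt m)}$ [FHZ14b]. We show that it is not subexponential.

**Theorem 1.4.** *There are acyclic shortest-path instances with at most $n$ non-sink vertices, each of outdegree at most two, on which one-permutation Random-Facet makes $2^{\Omega(n)}$ switches in expectation.*

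**Related work.** We borrow two devices from Friedmann, Hansen and Zwick: many edges in series make a change happen late, and many edges in parallel keep a change available. They use these to simulate a randomized counter, with gadgets large enough to behave correctly throughout a subexponential run. We instead embed a branching process in the recursion tree, so our gadgets need only work with constant probability at each node. Summing over nested sequences of calls is familiar from the analysis of abstract cubes [Mat94, Gär02].

Hansen and Zwick [HZ15, HZ26] designed refinements of Random-Facet, the latest of which takes $e^{\sqrt{(2+o(1))n}}$ steps on cubes. Our lower bounds do not cover these refinements. Parity and mean-payoff games have recently been solved in polynomial time by a search method of OpenAI that does not use pivoting; see [Com26, Fea26].

**Roadmap.** Section 2 defines the algorithm and unrolls its recursion. Section 3 gives the construction, and Section 4 describes the strategies that arise in it. Section 5 proves Theorem 1.1. Section 6 derives the two corollaries, and Section 7 proves Theorem 1.4. Section 8 lists open problems.

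## 2. Preliminaries

### 2.1 Shortest paths

An *instance* is a directed acyclic graph with edge costs and a sink, in which every other vertex has an outgoing edge. A *strategy* $\sigma$ is a set containing exactly one outgoing edge of each non-sink vertex. It determines a path from every vertex to the sink.

An edge $e$ leaving $w$ is *switchable* in $\sigma$ if taking $e$ and then following $\sigma$ is strictly cheaper than following $\sigma$ from $w$. We write $\sigma[e]$ for the strategy obtained by using $e$ at $w$.

In our instances the costs are distinct powers of two, so distinct paths have distinct costs. Every edge set $F$ that contains a strategy therefore contains a unique optimal strategy $\operatorname{opt}(F)$, namely its shortest-path tree. This is the only strategy in $F$ with no switchable edge in $F$.

### 2.2 Random-Facet

For a strategy $\sigma\subseteq F$, the call $\mathrm{RF}(F,\sigma)$ proceeds as follows.

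1. If $F=\sigma$, return $\sigma$.
2. Choose $e\in F\setminus\sigma$ uniformly at random, and let $\sigma'=\mathrm{RF}(F\setminus\{e\},\sigma)$.
3. If $e$ is switchable in $\sigma'$, switch it and return $\mathrm{RF}(F,\sigma'[e])$. Otherwise return $\sigma'$.

The call returns $\operatorname{opt}(F)$. Let $T(F,\sigma)$ be its expected number of switches. In a two-player game the algorithm is the same, with $F$ a set of edges of the improver.

**Timings.** A *timing* $\tau$ for $(F,\sigma)$ gives the edges of $F\setminus\sigma$ distinct times in $(0,1)$, and gives time $0$ to the edges of $\sigma$. For $e\in F\setminus\sigma$, define
$$F_e=\{f\in F:\tau(f)<\tau(e)\},\qquad F_e^+=F_e\cup\{e\},\qquad \sigma_e=\operatorname{opt}(F_e)[e].$$
We call $e$ a *pivot* if it is switchable in $\operatorname{opt}(F_e)$.

If $e\in\operatorname{opt}(F_e^+)$, then $e$ is a pivot. Indeed, $\operatorname{opt}(F_e)$ is then not optimal in $F_e^+$, and no edge of $F_e$ is switchable in it.

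**Lemma 2.1.** *If the edges of $F\setminus\sigma$ receive independent uniform times, then*
$$T(F,\sigma)=\mathbb E\sum_{\text{pivots }e}\bigl(1+T(F_e^+,\sigma_e)\bigr).$$

*Proof.* The nested calls in step 2 all use the same strategy $\sigma$. They remove the edges of $F\setminus\sigma$ in a uniformly random order, which we may take to be the order of decreasing time. The call that removes $e$ has edge set $F_e^+$, and its step 2 produces $\operatorname{opt}(F_e)$. If $e$ is a pivot, its step 3 makes one switch and runs $\mathrm{RF}(F_e^+,\sigma_e)$ with fresh randomness. Otherwise its step 3 makes no switch. ∎

## 3. The Construction

**Overview.** The graph is a stack of $r$ levels. Each level compares the distances of two vertices in the level below, and is *on* or *off* according to the result. Every vertex has one *home* edge, and a level that has not been disturbed uses only home edges.

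A level contains three *lanes* of length $k$. Turning the level off draws the lane vertices away from their home edges. When it is turned on again, the lanes reopen in a random order. If that order is $X,Y,Z$, then the next level goes through the states off, on, off, on. In every other order the next level is turned on once. So one recursive call produces more than one similar call, on average.

A lane reopens only when the last of its home edges comes back, which typically happens at time $1-O(1/k)$. The resulting call therefore loses only an $O(1/k)$ fraction of the edges outside the strategy. The home edges of undisturbed levels belong to the strategy, so none of them is lost. With $q$ copies of every other edge, the process can continue for about $k\log(q+1)$ levels.

**The graph.** The parameters are positive integers $r$, $k$ and $q$, where $k\ge10^5$ throughout.

Level $0$ consists of the sink $a_1$ and a vertex $b_1$ with a single home edge to $a_1$. For $1\le t\le r$, level $t$ has the two *inputs* $a_t$ and $b_t$, which lie in level $t-1$. For each lane $L\in\{X,Y,Z\}$, level $t$ contains *lane vertices* $u^L_1,\dots,u^L_k$ and *exit vertices* $v^L_1,\dots,v^L_k$. It also contains the vertex $b_{t+1}$.

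We omit $t$ from the names of lane and exit vertices, and we set
$$u^L_0=a_t,\qquad a_{t+1}=u^Z_k.$$
The following table gives the edges, for $1\le j\le k$. An edge belongs to the level of the vertex that it leaves.

| Vertex | Target of the home edge | Target of the $q$ parallel *away* edges |
|---|---|---|
| $u^L_j$ | $u^L_{j-1}$ | $v^L_j$ |
| $v^X_j$, $v^Y_j$ | $a_t$ | $b_t$ |
| $v^Z_j$ | $u^X_k$ | $b_t$ |
| $b_{t+1}$ | $u^Y_k$ | no away edges |

The graph is acyclic. It has $(6k+1)r+1\le7kr$ non-sink vertices, each of outdegree at most $q+1$.

**Costs.** Edges leaving lane vertices are *light*. They receive the costs $2^{-1},2^{-2},\dots$ in any order, so their total cost is less than $1$.

All other edges are *heavy*. We list them from the most expensive to the cheapest, beginning with level $0$ and continuing with levels $1,\dots,r$. Within level $t\ge1$ the order is:

1. the home edges of $v^X_k,\dots,v^X_1$;
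2. the home edges of $v^Y_k,\dots,v^Y_1$;
3. the home edges of $v^Z_k,\dots,v^Z_1$;
4. the edge leaving $b_{t+1}$;
5. for each lane $L$ in turn, the away edges of $v^L_1$, then those of $v^L_2$, and so on up to $v^L_k$.

Reading the whole list backwards, the heavy edges cost $1,2,4,\dots$. Each of them costs more than all later ones together.

**On and off.** Let $F$ contain a strategy, and let $D(w)$ be the integer part of the distance from $w$ to the sink in $F$. Equivalently, $D$ is the distance when light edges are free. Every shortest path is also shortest when light edges are free. Hence a strict comparison in terms of $D$ determines the choice made by $\operatorname{opt}(F)$.

Level $t$ is *on* in $F$ if $D(a_t)<D(b_t)$, and *off* if $D(a_t)>D(b_t)$. We use the same words for $t=r+1$. Level $1$ is always on.

Both $D(a_t)$ and $D(b_t)$ are multiples of the smallest heavy cost below level $t$. So whenever level $t\le r$ is on or off,
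$$|D(a_t)-D(b_t)|>\text{the total heavy cost of level }t.\tag{1}$$
Distances and optimal choices on levels $0,\dots,t$ depend only on the edges of $F$ in those levels.

**The starting strategy.** The strategy $\sigma_0$ uses an away edge at every lane vertex of level $1$, and the home edge at every other vertex.

## 4. Strategies

We first compute the optimal strategy within one level. We then identify the recursive calls that we will count.

**A level that is on.** A lane is *open* in $F$ if $F$ contains the home edges of all its lane vertices, and *closed* otherwise.

**Lemma 4.1.** *Suppose that level $t$ is on in $F$. Suppose also that, for every lane $L$ of level $t$ and every $j$, the set $F$ contains the home edge of at least one of $u^L_j$ and $v^L_j$. Then:*

1. *On level $t$, the strategy $\operatorname{opt}(F)$ uses every home edge that is in $F$. At the remaining vertices it uses the cheapest away edge in $F$.*
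2. *Level $t+1$ is on if $Z$ is open, or if $X$ is open and $Y$ is closed. In all other cases it is off.*

*Proof.* We treat the lanes in the order $X,Y,Z$, dropping the superscript. Let $g$ be the common target of the home edges of the lane's exit vertices, and let $\alpha_1<\dots<\alpha_k$ be the costs of these edges.

For $X$ and $Y$ we have $g=a_t$. For $Z$ we have $g=u^X_k$, and our calculation for $X$ will show that $D(g)-D(a_t)$ is zero or the cost of one heavy edge of lane $X$. In all cases, (1) gives
$$D(a_t)\le D(g)\qquad\text{and}\qquad D(g)+\alpha_j<D(b_t).$$
So $v_j$ uses its home edge whenever that edge is present, and then $D(v_j)=D(g)+\alpha_j$. If the edge is absent, then $D(v_j)$ is larger.

We show by induction on $j$ that $D(u_j)=D(a_t)$ if $u_1,\dots,u_j$ all have their home edges in $F$. Otherwise we show that $D(u_j)=D(g)+\alpha_i$, where $i\le j$ is the largest index for which the home edge of $u_i$ is absent.

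The case $j=0$ is trivial. For $j\ge1$, the inductive hypothesis gives
$$D(u_{j-1})<D(g)+\alpha_j\le D(v_j).$$
So $u_j$ uses its home edge if it is present. If it is absent, then the home edge of $v_j$ is present, and $D(u_j)=D(g)+\alpha_j$. This completes the induction. Since the away edges at a vertex are parallel, part 1 follows.

For part 2, let $\mu$ be the cost of the edge leaving $b_{t+1}$. Put $\delta_L=0$ if lane $L$ is open, and otherwise let $\delta_L$ be the cost $\alpha_i$ that occurs in the formula for $D(u^L_k)$. Then
$$D(b_{t+1})=D(a_t)+\delta_Y+\mu,\qquad
D(a_{t+1})=\begin{cases}D(a_t)&\text{if $Z$ is open,}\\ D(a_t)+\delta_X+\delta_Z&\text{if $Z$ is closed.}\end{cases}$$
Among the nonzero terms of $\delta_X,\delta_Y,\delta_Z,\mu$, each exceeds the sum of those after it. Part 2 follows. ∎

Applying the lemma repeatedly gives the following.

**Corollary 4.2.** *If level $t$ is on and $F$ contains all home edges of levels $t,\dots,r$, then $\operatorname{opt}(F)$ uses only home edges on those levels.*

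**A level that is off.** An index $j$ of lane $L$ is *live* in $F$ if $F$ contains an away edge of $u^L_j$ and an away edge of $v^L_j$. A level is *rich* in $F$ if each of its lanes has at least $3k/4$ live indices.

**Lemma 4.3.** *Suppose that level $t$ is off and rich in $F$, and that $F$ contains all its home edges. Then $\operatorname{opt}(F)$ uses an away edge at $u^L_j$ for every live index $j$ of every lane $L$ of level $t$. Moreover, level $t+1$ is on.*

*Proof.* Every vertex $w$ of level $t$ has $D(w)\ge D(b_t)$. Let $j$ be live in some lane, and let $\beta$ be the cost of an away edge of $v_j$ in $F$. Then $D(v_j)\le D(b_t)+\beta$.

A path from $u_{j-1}$ either follows the lane to $a_t$, or uses an edge leaving some $v_i$ with $i<j$. In the first case its heavy cost exceeds $D(b_t)+\beta$ by (1). The same holds in the second case, because every edge leaving $v_i$ costs more than $\beta$. So $u_j$ uses an away edge.

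Now take $j$ live in lane $Z$. From $a_{t+1}$ we can follow home edges to $u^Z_j$. With $\mu$ as before, we obtain
$$D(a_{t+1})\le D(b_t)+\beta<D(b_t)+\mu\le D(b_{t+1}).\qquad∎$$

**Primed calls.** A pair $(F,\sigma)$ with $\sigma\subseteq F$ is *primed at level $t$* if the following conditions hold.

- **(P1)** Below level $t$, the strategy $\sigma$ agrees with $\operatorname{opt}(F)$. Level $t$ is on in $F$.
- **(P2)** The set $F$ contains all home edges of level $t$. In each lane of level $t$, at least $3k/4$ lane vertices use away edges in $\sigma$.
- **(P3)** Above level $t$, the strategy $\sigma$ uses only home edges.

These conditions do not depend on which away edges above level $t$ are in $F$. If $E$ is the set of all edges, then $(E,\sigma_0)$ is primed at level $1$. By Corollary 4.2 and (P2), the strategy in a primed pair is not optimal, so the corresponding call makes at least one switch.

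**Triggers.** Put $p=e^{-10/k}$. Let $(F,\sigma)$ be primed at level $t$, and let $\tau$ be a timing. For each lane $L$ of level $t$, let $e_L$ be the latest of the home edges of its lane vertices, and let $\tau_L=\tau(e_L)$. The timing is *regular* if:

- $\tau_X,\tau_Y,\tau_Z\ge p$, and
- on level $t$, there are no $L$ and $j$ for which the home edges of $u^L_j$ and $v^L_j$ both have time at least $p$.

An irregular timing has no *triggers*. For a regular timing, the triggers are:

- the edge $e_X$, if $\tau_X<\min(\tau_Y,\tau_Z)$;
- the edge $e_Z$, unless $\tau_X<\tau_Z<\tau_Y$.

Thus a regular timing has two triggers if $\tau_X<\tau_Y<\tau_Z$, and one trigger in each of the other five orders. The triggers depend only on the times of the home edges of level $t$.

**Lemma 4.4.** *Let $(F,\sigma)$ be primed at level $t<r$, and let $e$ be a trigger. Then $e$ is a pivot. If level $t+1$ is rich in $F_e$, then $(F_e^+,\sigma_e)$ is primed at level $t+1$, and $\sigma_e$ does not depend on which away edges above level $t+1$ are in $F_e$.*

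*Proof.* We have $\sigma\subseteq F_e\subseteq F_e^+\subseteq F$. By (P1), both $\operatorname{opt}(F_e)$ and $\operatorname{opt}(F_e^+)$ agree with $\sigma$ below level $t$, and level $t$ is on in both sets. Both sets contain all edges of $F$ with time less than $p$. By (P2) and regularity, Lemma 4.1 applies to both.

Part 1 of that lemma shows that $e\in\operatorname{opt}(F_e^+)$, so $e$ is a pivot. It also shows that $\sigma_e$ agrees with $\operatorname{opt}(F_e^+)$ on levels $0,\dots,t$.

Next, level $t+1$ is off in $F_e$ and on in $F_e^+$. This follows from part 2 of the lemma in each of the two cases.

- If $e=e_X$, then all three lanes are closed in $F_e$, and only $X$ is open in $F_e^+$.
- If $e=e_Z$, then $Z$ is closed in $F_e$, and the definition of a trigger excludes the case where $X$ is open and $Y$ is closed. In $F_e^+$, lane $Z$ is open.

This proves (P1) at level $t+1$.

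By (P3), all home edges above level $t$ lie in $\sigma$, and hence in $F_e$. If level $t+1$ is rich in $F_e$, then Lemma 4.3 gives (P2), and shows that level $t+2$ is on in $F_e$. Corollary 4.2 then gives (P3), which is vacuous if $t+1=r$.

Finally, $\sigma_e$ uses only home edges above level $t+1$, and its other choices depend only on the edges of levels $0,\dots,t+1$. ∎

## 5. The Proof

We need two estimates. The first says that primed calls multiply, and the second says that the next level is usually rich.

**Lemma 5.1.** *Let $(F,\sigma)$ be primed at level $t$. If the home edges of level $t$ outside $\sigma$ receive independent uniform times, then the expected number of triggers is at least $1.1$.*

*Proof.* Let $s_L\in[3k/4,k]$ be the number of lane vertices of $L$ that use away edges in $\sigma$. Then $\tau_L$ is the maximum of $s_L$ independent uniform times. Hence
$$\Pr[\tau_X<\tau_Y<\tau_Z]=\frac{s_Z}{s_X+s_Y+s_Z}\cdot\frac{s_Y}{s_X+s_Y}\ge\frac3{11}\cdot\frac37=\frac9{77}.$$
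By a union bound, the probability that the timing is irregular is at most
$$3p^{3k/4}+3k(1-p)^2\le3e^{-7.5}+\frac{300}{k}<0.005.$$
The expected number of triggers is therefore at least $1+9/77-2\cdot0.005>1.1$. ∎

**Lemma 5.2.** *Suppose that the away edges of a level are present independently with probability $\rho$, where $\rho\ge e^{-\ell/10}$ and $\ell=\log(q+1)$. Then the level is rich with probability at least $0.99$.*

*Proof.* We first check that $(1-\rho)^q\le0.1$. We have $1-\rho\le\ell/10$. This settles the case $q=1$, and gives the bound $0.3^2$ for $2\le q\le6$. For $q\ge7$, we use $\rho\ge(q+1)^{-1/2}$ to obtain
$$(1-\rho)^q\le e^{-q/\sqrt{q+1}}\le e^{-7/\sqrt8}<0.1.$$
So the indices are live independently, each with probability at least $0.81$. By Hoeffding's inequality, the probability that some lane has fewer than $3k/4$ live indices is at most $3e^{-2(0.06)^2k}<0.01$. ∎

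In the induction, we reveal which away edges of a level have survived only when that level is reached.

**Lemma 5.3.** *Suppose that $r\le k\ell/100$, where $\ell=\log(q+1)$. Let $(H,\sigma)$ be primed at level $t$, where $H$ has no away edges above level $t$. Let $R$ contain each away edge above level $t$ independently with probability $\rho\ge p^{t-1}$. Then*
$$\mathbb E\,T(H\cup R,\sigma)\ge1.08^{\,r-t}.$$

*Proof.* We use downward induction on $t$. For $t=r$, a primed call makes at least one switch.

Let $t<r$ and $F=H\cup R$. The pair $(F,\sigma)$ is primed at level $t$ for every $R$. Give all edges outside $\sigma$ uniform times, independently of each other and of $R$. Lemmas 2.1 and 4.4 give
$$\mathbb E\,T(F,\sigma)\ge\mathbb E\sum_{\text{triggers }e}T(F_e^+,\sigma_e).\tag{2}$$

Condition on the times of the edges in levels $0,\dots,t$. This determines the triggers. Fix a trigger $e$. An away edge above level $t$ lies in $F_e$ exactly when it lies in $R$ and its time is less than $\tau(e)$. These events are independent, and each has probability
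$$\rho'=\rho\,\tau(e)\ge p^t\ge e^{-10r/k}\ge e^{-\ell/10}.$$
By Lemma 5.2, level $t+1$ is rich in $F_e$ with probability at least $0.99$.

Condition further on the away edges of level $t+1$ that lie in $F_e$, and suppose that the level is rich. Let $H'$ be $F_e^+$ without its away edges above level $t+1$. The set $H'$ is now fixed. By Lemma 4.4, so is $\sigma_e$, and $(H',\sigma_e)$ is primed at level $t+1$. The remaining away edges still lie in $F_e^+$ independently with probability $\rho'\ge p^t$. By the inductive hypothesis, the conditional expectation of $T(F_e^+,\sigma_e)$ is at least $1.08^{\,r-t-1}$.

Each trigger therefore contributes at least $0.99\cdot1.08^{\,r-t-1}$ to (2) in expectation. By linearity of expectation and Lemma 5.1,
$$\mathbb E\,T(F,\sigma)\ge1.1\cdot0.99\cdot1.08^{\,r-t-1}\ge1.08^{\,r-t}.\qquad∎$$

*Proof of Theorem 1.1.* Choose
$$q=\lfloor m/n\rfloor-1,\qquad \ell=\log(q+1),\qquad k=\bigl\lceil10^5\sqrt{n/\ell}\,\bigr\rceil,\qquad r=\lfloor n/(7k)\rfloor.$$
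Then $q\ge1$ and $1\le\ell\le n$. It follows that $10^5\le k\le2\cdot10^5\sqrt{n/\ell}$, and hence
$$r\ge\frac{\sqrt{n\ell}}{1.4\cdot10^6}-1.$$
In particular, $r\ge1$ for large $n$. The graph has at most $7kr\le n$ non-sink vertices, each of outdegree at most $q+1\le m/n$. Since $k^2\ell\ge10^{10}n$, we also have $r\le k\ell/100$.

Lemma 5.3 with $t=1$ and $\rho=1$ gives $T(E,\sigma_0)\ge1.08^{\,r-1}$. Since $\ell\ge\frac12\log(m/n)$, the theorem follows. ∎

## 6. Other Algorithms

Random-Facet inspects an instance only by asking whether an edge is switchable. So the lower bound transfers to any problem with the same strategies and the same switchable edges. In the games below, the improver owns the non-sink vertices of our graph, and the opponent has no choices.

**Parity games.** Give the sink a loop and priority $1$, and give the other vertices distinct priorities greater than $1$. Subdivide each original edge by a vertex of the opponent. Give these new vertices distinct odd priorities, larger than all previous ones and ordered like the edge costs.

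Every play reaches the sink. The valuation of Vöge and Jurdziński [VJ00] therefore compares two plays by the largest priority that occurs in exactly one of them. For plays that begin with different edges at the same vertex, this priority is odd, and it marks the most expensive edge on which they differ. The play containing it is worse for the improver. It is also the more expensive path, since the costs are distinct powers of two. So the switchable edges are unchanged.

**Mean-payoff, discounted and simple stochastic games.** Scale the costs so that the smallest is $1$. Use their negatives as rewards, and give the sink a loop of reward $0$. Every gain is then $0$ and every bias is minus the cost of the path to the sink, so the gain-bias valuation has the same switchable edges.

Distinct paths now differ in cost by at least $1$. Each has at most $n$ edges and costs less than $2^m$. A discount factor $\gamma$ with $1-\gamma<1/(n2^{m+1})$ changes each path cost by less than $1/2$, and so preserves all comparisons.

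For simple stochastic games, we allow arbitrary outdegrees and rational probabilities, and use the reduction of Zwick and Paterson [ZP96]. Map the rewards into $[0,1]$ by an increasing affine function. Replace each edge of reward $x$ by a random vertex. This vertex continues along the edge with probability $\gamma$, moves to a winning sink with probability $(1-\gamma)x$, and moves to a losing sink otherwise. The game is stopping, and its values are an increasing affine function of the discounted values.

**The matching upper bound.** An upper bound of order $2^{O(\sqrt{n\log(m/n)})}$ for non-binary games is due to Zwick [Zwi26]. We include a short proof for the algorithm exactly as stated in Section 2. It uses the hidden-dimension argument of [Kal92, MSW96].

In parity games, discounted games and stopping simple stochastic games, there is a real function $\varphi$ on the improver's strategies with two standard properties:

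- Every switch strictly increases $\varphi$.
- A strategy in $F$ with no switchable edge in $F$ maximizes $\varphi$ among the strategies in $F$.

One can take the sum of the vertex values or, for parity games, the sum of the ranks of the vertex valuations. Write $\varphi(F)$ for the maximum over the strategies in $F$.

**Proposition 6.1.** *If such a function $\varphi$ exists, and the improver has at most $n$ vertices and at most $m$ edges, where $m\ge2n$, then*
$$T(F,\sigma)\le\exp\bigl(2\sqrt{n\ln(m/n)}+4\sqrt n\bigr).$$

*Proof.* Let $y=\sqrt{n/\ln(m/n)}$ and $y_j=\min(\sqrt j,y)$. Define
$$U_N=\prod_{j=1}^N\Bigl(1+\frac{y_j}{j}\Bigr),\qquad W_h=\prod_{j=1}^h\Bigl(1+\frac1{y_j}\Bigr).$$
We have $W_{j-1}=y_j(W_j-W_{j-1})$, and the $y_j$ are nondecreasing. Hence $\sum_{j=0}^{h-1}W_j\le y_hW_h$ for $h\ge1$.

Call a vertex of the improver *settled* in $(F,\sigma)$ if every strategy $\sigma'\subseteq F$ with $\varphi(\sigma')\ge\varphi(\sigma)$ agrees with $\sigma$ there. Settled vertices stay settled in both recursive calls. Let $h$ be the number of unsettled vertices, and let $N$ be the number of edges of $F\setminus\sigma$ leaving them. Then $h\le N$.

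We prove $1+T(F,\sigma)\le U_NW_h$ by induction over the recursion. The case $F=\sigma$ is trivial. If the chosen edge $e$ leaves a settled vertex, then there is no second call, and the bound for the first call suffices.

Otherwise $e$ is uniform among $N$ edges, and the first call has parameters at most $N-1$ and $h$. A second call occurs only if $\varphi(F\setminus\{e\})<\varphi(F)$. Let $e_1,\dots,e_s$ be those of the $N$ edges with this property, in nondecreasing order of $\varphi(F\setminus\{e_i\})$. They belong to every optimal strategy in $F$, so they leave distinct vertices and $s\le h$.

After $e_i$ is switched, the value of $\varphi$ exceeds $\varphi(F\setminus\{e_j\})$ for all $j\le i$. The vertices that $e_1,\dots,e_i$ leave are therefore settled. So the second call has parameters at most $N-1$ and $h-i$. In this case, one plus the expected number of switches is at most
$$U_{N-1}W_h+\frac1N\sum_{i=1}^hU_{N-1}W_{h-i}\le U_{N-1}W_h\Bigl(1+\frac{y_h}{N}\Bigr)\le U_NW_h.$$
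This completes the induction. Finally,
$$\ln(U_mW_n)\le\sum_{j=1}^n\Bigl(\frac2{\sqrt j}+\frac1y\Bigr)+\sum_{j=n+1}^m\frac yj\le4\sqrt n+\frac ny+y\ln\frac mn,$$
which is the claimed bound. ∎

Theorem 1.1, the reductions above and Proposition 6.1 prove Corollary 1.2.

**The simplex method.** Associate a variable $x_e\ge0$ with each edge of our graph. Require the outflow to exceed the inflow by $1$ at every non-sink vertex, and minimize the total cost.

The feasible bases of this linear program are exactly the strategies, and every basic variable is at least $1$. An edge has negative reduced cost exactly when it is switchable, and no nonbasic edge has reduced cost zero. Thus the program is nondegenerate, and the Random-Facet simplex method on it is the algorithm of Section 2.

If $m\ge d^{1+\varepsilon}$, then $\log(m/d)\ge\frac{\varepsilon}{1+\varepsilon}\log m$. Theorem 1.1 with $n=d$ now gives the lower bound in Corollary 1.3. The upper bound is that of [MSW96], who show that the expected number of pivots is at most
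$$\exp\Bigl(2\sqrt{d\ln(m/\sqrt d)}+O(\sqrt d+\ln m)\Bigr).$$
For $m\le2^d$, this is $2^{O(\sqrt{d\log m})}$.

## 7. The one-permutation result

One-permutation Random-Facet [FHZ11a, FHZ14b] orders all edges at random, once, at the start. In step 2, every call removes the edge of $F\setminus\sigma$ that comes last in this order. Equivalently, all edges receive independent uniform times, and every call uses these same times on $F\setminus\sigma$.

Let $S(F,\sigma)$ be the number of switches that this algorithm makes. The proof of Lemma 2.1 shows that, for every choice of distinct times,
$$S(F,\sigma)=\sum_{\text{pivots }e}\bigl(1+S(F_e^+,\sigma_e)\bigr).\tag{3}$$

The difference from Section 5 is that losses no longer accumulate. An away edge with time less than $p$ survives every trigger, so the lanes can have constant length.

*Proof of Theorem 1.4.* Take $q=1$, $k=10^5$ and $r=\lfloor n/(7k)\rfloor$. Let $A$ be the set of away edges with time less than $p$. Since $p\ge e^{-1/10}$, Lemma 5.2 shows that each level is rich in $A$ with probability at least $0.99$, independently of the others. So levels $2,\dots,r$ are all rich in $A$ with probability at least $0.99^{\,r-1}$. Fix times for the away edges for which this holds.

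We claim the following. Let $(F,\sigma)$ be a fixed pair, primed at level $t$, such that $F$ contains every edge of $A$ above level $t$. Fix the times of the home edges below level $t$. Then, taking the expectation over the times of the other home edges,
$$\mathbb E\,S(F,\sigma)\ge1.1^{\,r-t}.$$

For $t=r$, this holds because a primed call makes at least one switch. For $t<r$, reveal the times of the home edges of level $t$. By Lemma 5.1, the expected number of triggers is at least $1.1$.

Every trigger $e$ has time at least $p$, so $F_e$ contains every edge of $A$ above level $t$. In particular, level $t+1$ is rich in $F_e$. By Lemma 4.4, the edge $e$ is a pivot and $(F_e^+,\sigma_e)$ is primed at level $t+1$.

This pair does not depend on the unrevealed times, because the home edges above level $t$ belong to $\sigma$, and so lie in $F_e$ whatever their times are. The inductive hypothesis therefore applies to it, and (3) proves the claim.

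Applying the claim to $(E,\sigma_0)$ and averaging over the times of the away edges gives
$$\mathbb E\,S(E,\sigma_0)\ge(0.99\cdot1.1)^{r-1}=2^{\Omega(n)}.\qquad∎$$

The reductions of Section 6 carry this bound to the games considered there and to linear programs.

## 8. Open problems

The refinements of Hansen and Zwick [HZ15, HZ26] draw their random facet from a pool that is collected during the run. Lemma 2.1 does not apply to them. Do they also require $2^{\Omega(\sqrt n)}$ steps on actual games?

For linear programs with $d$ equations and $2d$ variables, we obtain $2^{\Omega(\sqrt d)}$, while the upper bound is $2^{O(\sqrt{d\log d})}$. Proposition 6.1 shows that programs arising from games cannot supply the missing factor in the exponent. Can other linear programs do so?

Finally, our constants are far from optimal. It would be interesting to know whether binary games can force Random-Facet to make $e^{(2-o(1))\sqrt n}$ expected switches.
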